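\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rad}{rad}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title[Linear Nakayama Algebras and Fibered Links]{Derived Categories of Linear Nakayama Algebras and Higher Auslander Algebras arising from Fibered Links}
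\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every linear Nakayama algebra a finite set of fibered links in the $3$-sphere, and prove that this set is a complete derived invariant. We also determine which linear Nakayama algebras are fractionally Calabi--Yau. They are those whose link comes from a weighted homogeneous plane curve singularity, and up to derived equivalence they form three explicit families.

The main tool is the derived category of a surface. We also consider a full subcategory of it, made of $k+1$ shifted copies of the projective modules. The monodromy of the link decides whether its endomorphism algebra is a higher Auslander algebra.
\end{abstract}

\maketitle

{\let\thefootnote\relax\footnotetext{Keywords: Nakayama algebras, derived equivalence, fractionally Calabi--Yau algebras, higher Auslander algebras, replicated algebras, fibered links. MSC 2020: 16E35, 16G20, 57K10, 57K20.}}

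\tableofcontents

\section{Introduction}

D.~Happel and U.~Seidel determined in \cite{HS} which of the algebras $\K\mathbb A_n/\rad^r$ are piecewise hereditary, and found unexpected derived equivalences between them. Two problems have remained open for \emph{linear Nakayama algebras} $\K\mathbb A_n/I$, where $\mathbb A_n$ is linearly oriented and $I$ is any admissible ideal. The first is their classification up to derived equivalence; see the introduction of \cite{FOS}. Families of equivalences were found in \cite{Lad,LMR,DLR,Ued}, and the algebras with almost separate relations were classified in \cite{Fos}. The second is to decide which of them are fractionally Calabi--Yau. According to \cite{Kle}, not even a conjectural answer was available. We solve both problems.

A related construction is due to E.~Sen \cite{Sen}. He takes $k+1$ shifted copies of the module category of a Dynkin quiver inside its derived category. Morphisms stay within a copy or are extensions between consecutive copies, and the endomorphism algebra turns out to be a higher Auslander algebra. Chan, Iyama and Marczinzik \cite{CIM} related this phenomenon to the fractional Calabi--Yau property. The subcategory $\cV^k$ below, in the derived category of a surface, has the same shape as Sen's. A functor to this derived category lets us identify the Serre functor of a Nakayama algebra with the monodromy of a link.

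Throughout, $\K$ is an algebraically closed field and $A$ is a linear Nakayama algebra with $n\geq 2$ simple modules. Its indecomposable projectives are numbered so that the arrows give maps $P_i\to P_{i+1}$.

\begin{definition}\label{def diagram}
A \emph{diagram} of $A$ is an oriented disc with oriented chords $c_1,\ldots,c_n$ with the following property. For $i<j$, the chords $c_i$ and $c_j$ are disjoint if $\Hom_A(P_i,P_j)=0$, and cross once, positively, otherwise.

Attach a band to the disc at the two ends of each chord. This gives an oriented surface $\Sigma$, in which $c_i$ closes up to a curve $v_i$. Let
\[
h=\tau_{v_1}\tau_{v_2}\cdots\tau_{v_n}
\]
be the product of the right-handed Dehn twists. Then $\Sigma$ and $h$ are the fiber and the monodromy of an oriented link in $S^3$. We denote by $\cL(A)$ the finite set of isotopy classes of links obtained from the diagrams of $A$.
\end{definition}

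The curves $v_i$ define objects $V_i$ in the perfect derived category $\cF$ of a graded gentle algebra. Put $V=\bigoplus_i V_i$, and consider the full subcategory
\[
\cV^k=\add\{V[j]\mid 0\leq j\leq k\}\subset\cF .
\]
We will see that, for suitable gradings, its morphisms are
\begin{equation}\label{eq morphisms}
\Hom_{\cF}(V[i],V[j])=
\begin{cases}
A,&\text{if } j=i,\\
DA,&\text{if } j=i+1,\\
0,&\text{otherwise,}
\end{cases}
\end{equation}
where $D=\Hom_\K(-,\K)$. Our first result is the following.

\begin{theorem}\label{THM gamma}
Let $k\geq1$. The algebra $\Gamma^k:=\End_{\cF}(\bigoplus_{j=0}^kV[j])$ is the $k$-th replicated algebra of $A$. It is a higher Auslander algebra if and only if $h^{k+1}$ fixes the isotopy class of each unoriented curve $v_i$.
\end{theorem}

The category $\cF$ also settles the first problem.

\begin{theorem}\label{THM derived}
For linear Nakayama algebras $A$ and $A'$, the following are equivalent:
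\begin{enumerate}[label=\roman*)]
\item $A$ and $A'$ are derived equivalent;
\item $\cL(A)=\cL(A')$;
\item $\cL(A)\cap\cL(A')\neq\emptyset$.
\end{enumerate}
\end{theorem}

To state the answer to the second problem, we encode $A$ by a braid. Let $w=\sigma_{k_1}\cdots\sigma_{k_n}$ be a word involving all the generators $\sigma_1,\ldots,\sigma_{s-1}$ of the braid group on $s$ strands. Put $\delta=\sigma_1\cdots\sigma_{s-1}$ and
\[
x_p=\frac{p}{n+1}-k_p\qquad(1\leq p\leq n).
\]
List these points in increasing order, and assume that consecutive ones are at distance less than $1$. Let $A(w)$ be the linear Nakayama algebra on these vertices in which a path is nonzero exactly when its ends are at distance less than $1$. Every linear Nakayama algebra has this form. Let $\nu$ be the Serre functor of $D^b(A)$.

\begin{theorem}\label{THM CY}
For $A=A(w)$, the following are equivalent:
\begin{enumerate}[label=\roman*)]
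\item $A$ is twisted fractionally Calabi--Yau;
\item $A$ is fractionally Calabi--Yau;
\item $\Gamma^k$ is a higher Auslander algebra for some $k\geq1$;
\item the closure of the braid $\delta w$ is the link of an isolated weighted homogeneous plane curve singularity $f$;
\item $A$ is derived equivalent to $A(w')$ for a word $w'$ in the following table, where $\varepsilon=\sigma_1\sigma_2\cdots\sigma_p\sigma_1$.
\end{enumerate}
\[
\begin{array}{l|l|l|l}
f& &w'&n\\ \hline
y^p+x^q& p,q\geq2&(\sigma_1\cdots\sigma_{p-1})^{q-1}&(p-1)(q-1)\\
y(y^p+x^q)& p\geq1,\ q\geq2&\sigma_1\varepsilon^{q-1}&(p+1)q-p\\
xy(y^p+x^q)& p,q\geq1&\varepsilon^q\sigma_{p+1}\sigma_p\cdots\sigma_1&(p+1)(q+1)
\end{array}
\]
If $f$ has coprime weights $\alpha,\beta$ and degree $d$, then $\nu^d\cong[2(d-\alpha-\beta)]$, and $\Gamma^{d-1}$ is a higher Auslander algebra of global dimension $3d-2\alpha-2\beta-1$.
\end{theorem}

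Links built from ordered chord diagrams are the basket links of Rudolph \cite{Rud2} and the Coxeter links of Hironaka \cite{Hir}, who compared their homological monodromy with Coxeter elements. Casals \cite{Cas} recently recovered the torsion part of the Alexander module of a positive braid link from a quiver mutation class. Here we need the monodromy as a mapping class. Our functor $\rho$ below is an algebraic version of Seidel's restriction from a Lefschetz fibration to its fiber, and Lemma~\ref{lemma twists} is modelled on \cite[Section 5]{Sei}. The correspondence between spherical objects and simple curves is due to Opper \cite{Opp} and Auroux--Smith \cite{AS}.

Section~\ref{section prelim} collects preliminaries. Theorems~\ref{THM gamma}, \ref{THM derived} and~\ref{THM CY} are proved in Sections~\ref{section gamma}, \ref{section derived} and~\ref{section CY} respectively. We close with remarks and examples.

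\section{Preliminaries}\label{section prelim}

\subsection{Nakayama Algebras and Chord Diagrams}
For $i<j$ we write $i\sim j$ if $\Hom_A(P_i,P_j)\neq0$, and call $i$ and $j$ \emph{adjacent}. We have $i\sim i+1$ for all $i$, and $i\sim l$ implies $i\sim j\sim l$ for $i<j<l$. Since the quiver is a tree, an automorphism of $A$ fixing each $P_i$ up to isomorphism is inner. We write $S_i$ for the top of $P_i$, and $\Hom^*$ for the sum of the morphism spaces of all degrees.

\begin{lemma}\label{lemma word}
The algebra $A$ is isomorphic to $A(w)$ for some $w$, and it has a diagram.
\end{lemma}

\begin{proof}
We choose real numbers $y_1<\cdots<y_n$ such that, for $i<j$, we have $i\sim j$ if and only if $y_j-y_i<1$. Given $y_1,\ldots,y_{j-1}$, let $g$ be minimal with $g\sim j$. Take a generic $y_j$ between $\max(y_{j-1},y_{g-1}+1)$ and $y_g+1$, omitting the term $y_{g-1}+1$ if $g=1$. After a translation, $y_i=\theta_i-k_i$ with distinct $\theta_i\in(0,1)$ and integers $k_i$ of minimum $1$. Listing the $\sigma_{k_i}$ by increasing $\theta_i$ gives $w$.

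Now take the chords of a half-plane running from $y_i-1$ to $y_i$. All their crossings have the same sign, so they form a diagram for one orientation of the half-plane.
\end{proof}

We call this the \emph{standard diagram} of $A(w)$.

Unless stated otherwise, a \emph{curve} is an isotopy class of unoriented simple closed curves. We write $\iota$ for the geometric intersection number. The sign of the algebraic intersection number is fixed by
\[
[\tau_c c']=[c']-\langle c,c'\rangle[c],
\]
and this is the sign meant in Definition~\ref{def diagram}. If $\iota(c,c')=1$, then $\iota(c',\tau_cc')=1$ and $\tau_{c'}\tau_c c'=c$; see \cite[Chapter 3]{FM}.

\begin{definition}
An \emph{$A$-configuration} on an oriented surface is a sequence of curves $v_1,\ldots,v_n$, linearly independent in homology modulo $2$, such that:
\begin{enumerate}[label=(C\arabic*)]
\item for $i<j$, the number $\iota(v_i,v_j)$ is $1$ if $i\sim j$, and $0$ otherwise;
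\item $\iota(v_i,\tau_{v_j}v_l)=0$ whenever $i<j<l$ and $i\sim l$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lemma diagram configuration}
The curves of a diagram of $A$ form an $A$-configuration.
\end{lemma}

\begin{proof}
Only (C2) needs an argument. The three chords cross pairwise, and $\tau_{v_j}v_l$ is one of the two resolutions of the crossing of $v_j$ and $v_l$. One resolution can be drawn disjoint from $v_i$. The other has algebraic intersection number $\pm2$ with $v_i$. Since $\langle v_i,\tau_{v_j}v_l\rangle=1-1=0$, we have the first one.
\end{proof}

Let $a_i$ be the cocore of the $i$-th band. These arcs cut $\Sigma$ into a disc, and $\iota(v_j,a_i)=\delta_{ij}$. This property characterizes the curve $v_j$.

The pair $(\Sigma,h)$ is obtained from a disc by plumbing $n$ positive Hopf bands, which is why it defines a link in $S^3$ \cite{Sta}. The fiber of a fibered link is unique. So two such pairs define isotopic oriented links if and only if an orientation-preserving homeomorphism conjugates the monodromies, as mapping classes relative to the boundary.

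\subsection{Derived Category of a Surface}
Let $S$ be a compact oriented surface with a line field and at least two marked points on each boundary component. Its topological Fukaya category $\cF$ is the perfect derived category of a smooth and proper graded gentle algebra \cite{HKK,LP}. It has a Serre functor $\mathbb S$. We use the following results of \cite[Theorem 4.3]{HKK} and \cite[Sections 2--5]{OPS}, in which arcs and closed curves may cross themselves.

\begin{enumerate}[label=(F\arabic*)]
\item The indecomposable objects are given by graded arcs between marked points, and by graded primitive closed curves with an indecomposable local system. A closed curve is gradable if and only if its winding number is zero.
\item Let $X$ lie on a closed curve $c$, with a local system of rank one. Let $Y$ lie on an arc $c'$, or on a different closed curve $c'$ with a local system of rank one. Then $\Hom^*(X,Y)$ and $\Hom^*(Y,X)$ have bases indexed by the crossings of $c$ and $c'$ in minimal position. The degree of a basis element is the index of the crossing. Moreover, $\dim\End^*(X)=2+2t$, where $t$ is the self-intersection number of $c$. Two arcs with a common endpoint admit a nonzero graded morphism in at least one direction.
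\item If $X$ lies on a closed curve, then $\mathbb SX\cong X[1]$ and $X$ belongs to a homogeneous tube. If its local system has rank greater than one, then $\End(X)\neq\K$.
\item The cone of the morphism given by a crossing lies on the resolution of that crossing.
\end{enumerate}

We call an object on a simple closed curve with a local system of rank one a \emph{loop}. A loop $X$ is $1$-spherical, so the twist
\[
T_XY=\operatorname{cone}(\Hom^*(X,Y)\otimes X\to Y)
\]
is an autoequivalence \cite{ST}. We fix the orientation convention for $\cF$ so that, if an arc $b$ crosses the curve $c$ of $X$ once, then (F4) places $T_Xb$ on $\tau_cb$. A \emph{boundary arc} is an arc along the boundary between consecutive marked points.

\begin{lemma}\label{lemma loops}
\begin{enumerate}[label=\arabic*)]
\item If $\End^*(X)\cong\K\oplus\K[-1]$ and $X$ is orthogonal on both sides to all boundary arcs, then $X$ is a loop.
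\item If $X$ and $Y$ are loops on $c$ and $c'$, and $c$ is nonseparating, then $T_XY$ is a loop on $\tau_cc'$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) The object $X$ is indecomposable. Every arc shares an endpoint with a boundary arc, so $X$ lies on a closed curve. The local system has rank one by (F3), and the curve is simple by (F2).

2) The functor $T_X$ fixes the boundary arcs. By 1), $T_XY$ is a loop on some curve $c''$. Since $c$ is nonseparating, it is the core of an annulus bounded by two arcs based at a marked point. Hence $S$ has a triangulation whose arcs cross $c$ at most once. For each of these arcs $b$,
\[
\iota(c'',\tau_cb)=\dim\Hom^*(T_XY,T_Xb)=\iota(c',b)=\iota(\tau_cc',\tau_cb).
\]
A curve is determined by its intersection numbers with a triangulation, so $c''=\tau_cc'$.
\end{proof}

\subsection{Higher Auslander Algebras}
An algebra $\Gamma$ is a \emph{higher Auslander algebra} if $\operatorname{gldim}\Gamma\leq e+1\leq\operatorname{domdim}\Gamma$ for some $e\geq1$. The algebra $A$ is \emph{twisted fractionally Calabi--Yau} if $\nu^\ell A\cong A[m]$ for some $\ell\geq1$ and $m\geq0$. It is \emph{fractionally Calabi--Yau} if $\nu^\ell\cong[m]$ as functors for some such $\ell$ and $m$.

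The \emph{replicated algebra} $A^{(k)}$ is the $(k+1)\times(k+1)$ matrix algebra with $A$ on the diagonal, $DA$ on the subdiagonal, and zeros elsewhere.

\begin{theorem}[{\cite[Theorem 3.1]{CIM}}]\label{thm CIM}
Let $\ell\geq2$ and $m\geq0$, and let $A$ have finite global dimension. Then $\nu^\ell A\cong A[m]$ if and only if $A^{(\ell-1)}$ is a higher Auslander algebra of global dimension $\ell+m-1$.
\end{theorem}

\section{Endomorphism Algebra of the Category $\cV^k$}\label{section gamma}

Fix a diagram of $A$. Choose finitely many simple arcs in $\Sigma$ with distinct endpoints on the boundary, among them $a_1,\ldots,a_n$. Form an oriented surface $S$ by attaching a further band, called a \emph{handle}, at the ends of each chosen arc $a$. Then $a$ closes up to a nonseparating curve $\hat a$.

By the bigon criterion, curves in $\Sigma$ have the same intersection numbers in $\Sigma$ and in $S$, and $\iota(c,\hat a)=\iota(c,a)$ for every curve $c\subset\Sigma$. Indeed, the boundary of a bigon cannot run exactly once through a handle.

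The curves $v_i$ and $\hat a$ form a basis of $H_1(S;\Z)$. So there is a line field for which they all have winding number zero. Choose marked points that include the endpoints of the cocores of the handles, and let $\cF$ be the resulting category. Let $V_i$ be a loop on $v_i$.

\begin{lemma}\label{lemma endomorphisms}
Let $A'$ be a linear Nakayama algebra, and let $V'_1,\ldots,V'_n$ be loops on an $A'$-configuration in $S$. After shifting the $V_i'$, their sum $V'$ satisfies $\End(V')\cong A'$ and $\Hom(V',V'[1])\cong DA'$ as bimodules. Moreover, $\Hom(V',V'[t])=0$ for $t\neq0,1$.
\end{lemma}

\begin{proof}
By (F2), for $i<j$ the space $\Hom^*(V'_i,V'_j)$ has dimension $1$ if $i\sim j$, and is zero otherwise. Let $i<j<l$ with $i\sim l$. By (C2) and Lemma~\ref{lemma loops}, we have $\Hom^*(V'_i,T_{V'_j}V'_l)=0$. This says that the composition
\[
\Hom^*(V'_j,V'_l)\otimes\Hom^*(V'_i,V'_j)\to\Hom^*(V'_i,V'_l)
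\]
is bijective. Shift the objects so that each $\Hom^*(V'_i,V'_{i+1})$ lies in degree $0$. Then every $\Hom^*(V'_i,V'_j)$ with $i<j$ lies in degree $0$ and is spanned by a product of these maps.

By (F3) and Serre duality, the morphisms in the other direction lie in degree $1$. Thus $\End(V')\cong A'$, and $\Hom(V',V'[1])$ is $DA'$ twisted by an automorphism that fixes the idempotents. This automorphism is inner.
\end{proof}

We shift the $V_i$ as in the lemma. This proves \eqref{eq morphisms}, and hence $\Gamma^k\cong A^{(k)}$. The bimodule that glues consecutive copies of $A$ in $\Gamma^k$ also relates $D^b(A)$ to $\cF$.

\begin{proposition}\label{prop adjunction}
There is a triangle functor $\rho:D^b(A)\to\cF$ with $\rho P_i=V_i$ and with a right adjoint $R$. For each $X\in D^b(A)$, the unit fits into a triangle
\begin{equation}\label{eq unit}
X\to R\rho X\to\nu X[-1]\to X[1].
\end{equation}
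In particular, if $\Hom^*(Y,X)=0$, then $\rho$ is bijective on $\Hom^*(X,Y)$.
\end{proposition}

\begin{proof}
Let $B$ be the dg endomorphism algebra of $V$, and let $B'\subset B$ be its truncation in degrees $\leq0$. By Lemma~\ref{lemma endomorphisms}, the map $B'\to A$ is a quasi-isomorphism. The bimodule $B/B'$ has cohomology only in degree $1$, so it corresponds to $DA[-1]$.

Identify $D^b(A)$ with the perfect derived category of $B'$. Put $\rho=-\otimes^{L}_{B'}V$ and $R=\RHom(V,-)$. The functor $R$ takes values in $D^b(A)$, because $\cF$ is proper and $A$ has finite global dimension. Tensoring $X$ with $B'\to B\to B/B'$ gives \eqref{eq unit}. The last claim follows from $\Hom^*(X,\nu Y)\cong D\Hom^*(Y,X)$.
\end{proof}

Let $W_i$ be a loop on $\hat a_i$. The space $\Hom^*(P_j,RW_i)=\Hom^*(V_j,W_i)$ has dimension $\delta_{ij}$. We may therefore shift $W_i$ so that
\begin{equation}\label{eq simples}
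RW_i\cong S_i .
\end{equation}

An object $E$ is \emph{exceptional} if $\End^*(E)=\K$. A sequence $(E_1,\ldots,E_r)$ of such objects is \emph{exceptional} if $\Hom^*(E_j,E_i)=0$ for $j>i$. It is \emph{full} if it generates $D^b(A)$.

\begin{lemma}\label{lemma exceptional}
If $E$ is exceptional, then $\rho E$ is a loop on a curve in $\Sigma$ that is nonseparating in $S$. The curves of a full exceptional sequence form a basis of $H_1(\Sigma;\Z/2)$.
\end{lemma}

\begin{proof}
Applying $\Hom^*(E,-)$ to \eqref{eq unit} with $X=E$ gives $\End^*(\rho E)\cong\K\oplus\K[-1]$. The image of $\rho$ is built from the $V_i$, so it is orthogonal to the boundary arcs and to the cocores of the handles. By Lemma~\ref{lemma loops} and (F2), $\rho E$ is a loop on a curve $c\subset\Sigma$.

By \eqref{eq simples}, we have $\iota(c,\hat a_i)=\dim\Hom^*(E,S_i)$. Modulo $2$, this is the coefficient of $[P_i]$ in the class of $E$ in $K_0(A)$. That class is primitive, and the classes of a full exceptional sequence form a basis. Both claims follow.
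\end{proof}

Let $\cE$ be the subcategory generated by an exceptional sequence $(E_1,\ldots,E_r)$. We call a morphism $e:\rho Z\to Y$ \emph{universal for $\cE$} if $Z\in\cE$ and the induced map $\Hom^*(E,Z)\to\Hom^*(\rho E,Y)$ is bijective for all $E\in\cE$. Such a morphism exists for every $Y\in\cF$, because the inclusion of $\cE$ has a right adjoint.

\begin{lemma}\label{lemma twists}
If $e:\rho Z\to Y$ is universal for $\cE$, then its cone is isomorphic to $T_{\rho E_1}\cdots T_{\rho E_r}Y$.
\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=0$ being clear. Put $H=\Hom^*(E_r,Z)\cong\Hom^*(\rho E_r,Y)$. There is a triangle $H\otimes E_r\to Z\to Z'$ with $Z'$ in the subcategory $\cE'$ generated by $E_1,\ldots,E_{r-1}$.

The composition $H\otimes\rho E_r\to\rho Z\to Y$ is the evaluation map. The octahedral axiom gives $e':\rho Z'\to T_{\rho E_r}Y$, with the same cone as $e$, such that $(\mathrm{id},e,e')$ is a morphism of triangles. For $j<r$, the functor $\rho$ is bijective on $\Hom^*(E_j,E_r)$ by Proposition~\ref{prop adjunction}. By the five lemma, $e'$ is universal for $\cE'$, and the induction hypothesis applies.
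\end{proof}

Put $T=T_{V_1}\cdots T_{V_n}$. By Lemma~\ref{lemma loops}, $T$ sends a loop on $c$ to a loop on $hc$. The counit is universal for $D^b(A)$. So Lemma~\ref{lemma twists}, applied to $(P_1,\ldots,P_n)$, gives triangles
\begin{equation}\label{eq counit}
\rho RY\to Y\to TY\to\rho RY[1].
\end{equation}

\begin{proposition}\label{prop serre}
We have $RTY\cong\nu RY$ for all $Y\in\cF$. Consequently, for $N\geq0$,
\[
\dim\Hom^*(P_j,\nu^NS_i)=\iota(h^{-N}v_j,a_i).
\]
\end{proposition}

\begin{proof}
Apply $R$ to \eqref{eq counit}. The map $R\rho RY\to RY$ is split by the unit. Hence $RTY[-1]$ is isomorphic to the cone of the unit, which is $\nu RY[-1]$ by \eqref{eq unit}.

With \eqref{eq simples}, this gives $\Hom^*(P_j,\nu^NS_i)\cong\Hom^*(V_j,T^NW_i)$. This space has dimension $\iota(v_j,h^N\hat a_i)=\iota(h^{-N}v_j,a_i)$.
\end{proof}

\begin{corollary}\label{cor periodic}
For $\ell\geq1$, the following are equivalent:
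\begin{enumerate}[label=\alph*)]
\item $\nu^\ell A\cong A[m]$ for some $m$;
\item $h^\ell v_j=v_j$ for all $j$;
\item $\nu^\ell\cong[m]$ for some $m$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assume a). The functor $\nu^\ell[-m]$ permutes the $P_i$ and preserves morphism spaces, so it fixes each $P_i$, and therefore each $S_i$. By Proposition~\ref{prop serre}, $\iota(h^{-\ell}v_j,a_i)=\delta_{ij}$. This gives b).

Assume b). By Proposition~\ref{prop serre}, $\nu^\ell S_i\cong S_i[m_i]$ for some integers $m_i$. The graded space $\Hom^*(S_{i+1},S_i)$ is nonzero and finite dimensional, so all $m_i$ equal one integer $m$. Thus $\nu^\ell[-m]$ fixes each $S_i$, and hence each $P_i$. The bimodule complex defining this functor is therefore $A$ twisted by an automorphism fixing each $P_i$. That automorphism is inner, so c) holds. Clearly c) implies a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM gamma}]
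We have seen that $\Gamma^k\cong A^{(k)}$. Now combine Corollary~\ref{cor periodic} with Theorem~\ref{thm CIM}.
\end{proof}

\section{Derived Equivalences}\label{section derived}

\subsection{From Links to Tilting Complexes}
For a diagram, put $u_i=\tau_{v_1}\cdots\tau_{v_{i-1}}v_i$. Since $\tau_{v_j}$ fixes $\hat a_i$ for $j\neq i$, we have
\begin{equation}\label{eq u}
h=\tau_{u_n}\cdots\tau_{u_1},\qquad h\hat a_i=\tau_{u_i}\hat a_i,\qquad \iota(u_i,\hat a_j)=\delta_{ij}\quad(j\geq i).
\end{equation}

\begin{lemma}\label{lemma cone}
Let $a$ be one of the arcs used to build $S$, and let $u$ be a curve with $\iota(u,\hat a)=1$. Let $\rho Z\to W\to W'\to\rho Z[1]$ be a triangle in which $W$ and $W'$ are loops on $\hat a$ and $\tau_u\hat a$. Then $\rho Z$ is a loop on $u$.
\end{lemma}

\begin{proof}
The cocore of the handle of $a$ is orthogonal to $\rho Z$ but not to $W$. So $W$ is not a summand of $\rho Z$, and the map $W\to W'$ is nonzero. It spans $\Hom^*(W,W')$, because $\iota(\hat a,\tau_u\hat a)=1$. Hence $\rho Z[1]\cong T_WW'$, which is a loop on $\tau_{\hat a}\tau_u\hat a=u$.
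\end{proof}

\begin{proposition}\label{prop link to derived}
If a diagram of $A$ and a diagram of $A'$ define isotopic links, then $A$ and $A'$ are derived equivalent.
\end{proposition}

\begin{proof}
We may identify the two surfaces so that the monodromies agree. Both algebras have $n=\operatorname{rank}H_1(\Sigma)$ simple modules. Let $v'_i$, $a'_i$, $u'_i$ belong to the diagram of $A'$. Build $S$ with handles for all the arcs $a_i$ and $a'_i$, and construct $\rho$ from the diagram of $A$.

\emph{Step 1: an exceptional sequence.} Let $W'_i$ be a loop on $\hat a'_i$, and put $X_i=RW'_i$. By \eqref{eq counit}, \eqref{eq u} and Lemma~\ref{lemma cone}, the object $\rho X_i$ is a loop on $u'_i$. For $j\geq i$, we get
\[
\dim\Hom^*(X_i,X_j)=\dim\Hom^*(\rho X_i,W'_j)=\iota(u'_i,\hat a'_j)=\delta_{ij}.
\]
So $(X_n,\ldots,X_1)$ is an exceptional sequence. Let $\cE$ be the subcategory it generates.

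\emph{Step 2: the sequence is full.} Let $\rho Z_j\to W_j$ be universal for $\cE$. By Lemma~\ref{lemma twists}, its cone is a loop on
\[
\tau_{u'_n}\cdots\tau_{u'_1}\hat a_j=h\hat a_j=\tau_{u_j}\hat a_j .
\]
By Lemma~\ref{lemma cone}, $\rho Z_j$ is a loop on $u_j$. Hence $\dim\Hom^*(Z_j,S_i)=\iota(u_j,\hat a_i)=\delta_{ij}$ for $i\geq j$. So the minimal complex of projectives representing $Z_j$ consists of one copy of $P_j$ and of copies of $P_i$ with $i<j$. By induction on $j$, every $P_j$ lies in $\cE$.

\emph{Step 3: mutation.} Mutation replaces an exceptional pair $(E,F)$ by $(L_EF,E)$, where $L_EF$ is the cone of $\Hom^*(E,F)\otimes E\to F$. This operation is invertible and preserves full exceptional sequences. By Proposition~\ref{prop adjunction}, $\rho L_EF\cong T_{\rho E}\rho F$. So, on curves, mutation is the move $(c,c')\mapsto(\tau_cc',c)$.

A succession of these moves turns $(v'_1,\ldots,v'_n)$ into $(u'_n,\ldots,u'_1)$. Applying the inverse mutations to $(X_n,\ldots,X_1)$, we obtain a full exceptional sequence $(Y_1,\ldots,Y_n)$ such that $\rho Y_i$ is a loop on $v'_i$.

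The functor $\rho$ is bijective on $\Hom^*(Y_i,Y_j)$ for $i<j$. By Lemmas~\ref{lemma diagram configuration} and~\ref{lemma endomorphisms}, we can shift the $Y_i$ so that their sum is a tilting complex with endomorphism algebra $A'$. The claim follows from Rickard's theorem \cite{Ric}.
\end{proof}

\subsection{From Tilting Complexes to Links}
We first show that configurations come from diagrams.

\begin{lemma}\label{lemma basket}
Let $C_1,\ldots,C_n$ be an $A'$-configuration on $\Sigma$ whose classes form a basis of $H_1(\Sigma;\Z/2)$. Then $\Sigma$ is homeomorphic to the surface of a diagram of $A'$, by an orientation-preserving homeomorphism that sends each $C_i$ to the $i$-th curve of the diagram.
\end{lemma}

\begin{proof}
Give $\Sigma$ a hyperbolic metric with geodesic boundary, and represent the $C_i$ by geodesics. A \emph{line} is a lift of some $C_i$ to the universal cover. If $\lambda_i$ is a line over $C_i$, we write $g_i$ for a generator of its stabilizer. We use two facts.
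\begin{enumerate}[label=(\alph*)]
\item If $i$ and $j$ are adjacent, the lines over $C_j$ that meet $\lambda_i$ form one orbit of $g_i$. This holds because $C_i$ and $C_j$ meet once.
\item Take conjugates of elements $g_i$ with pairwise distinct indices. A product of powers of them is trivial only if all exponents vanish. This holds because the $C_i$ are independent in homology.
\end{enumerate}

\emph{Step 1: triangles.} Let $i<j<l$ with $i\sim l$. We claim that there are three pairwise intersecting lines over $C_i$, $C_j$, $C_l$. This is clear if the three curves have a common point. Otherwise, the resolution $\tau_{C_j}C_l$ meets $C_i$ in two points, and by (C2) these two curves bound a bigon. One side of the bigon runs along $C_j$ to the resolved crossing and then along $C_l$. Lifting the bigon gives the three lines. By (a), any two intersecting lines over two of the three curves belong to such a triple.

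\emph{Step 2: choice of lines.} We choose $\lambda_1,\ldots,\lambda_n$ inductively, so that $\lambda_i$ meets $\lambda_j$ whenever $i\sim j$. Suppose that $\lambda_1,\ldots,\lambda_{l-1}$ have been chosen. The indices $j$ with $j\sim l$ are pairwise adjacent. If there are at most two of them, the required $\lambda_l$ exists by (a) or by Step~1.

Otherwise, for each pair $j,j'$ of these indices choose a line $\mu_{jj'}$ over $C_l$ that meets $\lambda_j$ and $\lambda_{j'}$. For three indices $j,j',j''$, fact (a) gives
\[
\mu_{jj'}=g_j^{r}\mu_{jj''},\qquad \mu_{j'j''}=g_{j'}^{r'}\mu_{jj'},\qquad \mu_{jj''}=g_{j''}^{r''}\mu_{j'j''}.
\]
Then $g_{j''}^{r''}g_{j'}^{r'}g_j^{r}$ stabilizes a line over $C_l$, so $r=r'=r''=0$ by (b). Thus all the $\mu_{jj'}$ coincide, and we take this line as $\lambda_l$.

\emph{Step 3: the crossings are close together.} Let $s_i\subset\lambda_i$ be the smallest segment containing all crossings of $\lambda_i$ with the other chosen lines. We arrange that $s_i$ is shorter than $C_i$.

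Let $j$ and $l$ be adjacent to $i$, possibly equal, and let $r\neq0$. Then $g_i^r\lambda_j$ is disjoint from $\lambda_l$. Indeed, if they met, then $g_i^r\lambda_j=g_l^{r'}\lambda_j$ for some $r'$, contradicting (b).

The neighbors of $i$ below $i$ are pairwise adjacent, and so are those above $i$. So the union $Z$ of their lines has one or two connected components. Let $\lambda_j$ be the line in the component of the smallest neighbor that crosses $\lambda_i$ first, in the direction of $g_i$. The line $g_i\lambda_j$ separates the universal cover and misses $Z$. Hence all crossings of that component with $\lambda_i$ come before $g_i\lambda_j$.

If there is a second component, then $1<i<n$ and no index below $i$ is adjacent to one above $i$. This component misses all lines $g_i^r\lambda_j$, so it lies between two consecutive ones. Translating $\lambda_{i+1},\ldots,\lambda_n$ by a power of $g_i$ moves it between $\lambda_j$ and $g_i\lambda_j$. This preserves the intersection pattern and the lengths of all the other segments. In both cases $s_i$ is now shorter than $C_i$.

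\emph{Step 4: the disc.} The connected set $K=\bigcup_i s_i$ embeds in $\Sigma$. Indeed, each $s_i$ embeds, and the only point of $C_i\cap C_j$, if there is one, is the image of $\lambda_i\cap\lambda_j\in s_i\cap s_j$.

Add the bounded complementary regions to $K$ to obtain a contractible compact set $\widehat K$. Two translates of $\widehat K$ are disjoint or nested. A nontrivial deck transformation cannot map a nonempty compact set into itself, so $\widehat K$ also embeds in $\Sigma$.

The part of $C_i$ outside the image of $s_i$ is an open arc without crossings. It lies outside the image of $\widehat K$, since $C_i$ is not contractible. Therefore a regular neighborhood $\Delta$ of this image is a disc that contains all crossings and meets each $C_i$ in one chord.

Orient the curves so that $\langle C_i,C_{i+1}\rangle=1$. For $i<j<l$ with $i\sim l$, condition (C2) gives $\langle C_i,C_l\rangle=\langle C_i,C_j\rangle\langle C_j,C_l\rangle$. So all crossings are positive, and the chords form a diagram of $A'$.

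The surface $\Sigma'$ of this diagram is a neighborhood of $\Delta\cup\bigcup_iC_i$. By the assumption on homology, $H_*(\Sigma,\Sigma';\Z/2)=0$. By excision, each component of the closure of $\Sigma\setminus\Sigma'$ is an annulus with exactly one boundary circle on $\Sigma'$. So $\Sigma$ is obtained from $\Sigma'$ by adding collars.
\end{proof}

\begin{proposition}\label{prop derived to link}
If $A$ and $A'$ are derived equivalent, then $\cL(A)\subset\cL(A')$.
\end{proposition}

\begin{proof}
Fix any diagram of $A$, and construct $\rho$ from it. The images $Y_1,\ldots,Y_n\in D^b(A)$ of the indecomposable projective $A'$-modules form a full exceptional sequence. By Lemma~\ref{lemma exceptional}, $\rho Y_i$ is a loop on a curve $C_i\subset\Sigma$, and these curves form a basis of $H_1(\Sigma;\Z/2)$.

The functor $\rho$ is bijective on $\Hom^*(Y_i,Y_j)$ for $i<j$. This gives (C1) for $A'$. If $i<j<l$ and $i\sim l$ in $A'$, then the composition of nonzero maps $\rho Y_i\to\rho Y_j\to\rho Y_l$ is nonzero. So $\Hom^*(\rho Y_i,T_{\rho Y_j}\rho Y_l)=0$, which gives (C2).

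Put $h'=\tau_{C_1}\cdots\tau_{C_n}$. By Lemma~\ref{lemma basket}, the pair $(\Sigma,h')$ comes from a diagram of $A'$. It remains to show that $h'=h$.

Apply Lemma~\ref{lemma twists} to the counit $\rho RW_i\to W_i$, once with the sequence of the $P_j$ and once with that of the $Y_j$. This gives $h'\hat a_i=h\hat a_i$. The group $\pi_1(S)$ is the free product of $\pi_1(\Sigma)$ with one infinite cyclic group for each handle. Hence the free homotopy class of a curve that runs exactly once through one handle, and through no other, determines its part in $\Sigma$ up to homotopy relative to the endpoints. So $h'a_i$ and $ha_i$ are homotopic relative to their endpoints. The arcs $a_i$ cut $\Sigma$ into a disc, and therefore $h'=h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM derived}]
Proposition~\ref{prop derived to link}, used in both directions, shows that i) implies ii). By Lemma~\ref{lemma word}, ii) implies iii). Proposition~\ref{prop link to derived} shows that iii) implies i).
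\end{proof}

\section{Fractionally Calabi--Yau Nakayama Algebras}\label{section CY}

\subsection{Positive Braids}

\begin{lemma}\label{lemma braid}
The link of the standard diagram of $A(w)$ is the closure of $\delta w$, up to reversing the orientation of all components simultaneously.
\end{lemma}

\begin{proof}
The Seifert surface of the closed braid consists of stacked discs $\Delta_1,\ldots,\Delta_s$ and one band for each letter. The discs and the bands of $\delta$ form a single disc $\Delta$. Going around $\partial\Delta$, we meet the ends of the remaining bands on $\Delta_s$, then those on $\Delta_{s-1}$, and so on, each time in the order of the word. So the band of the $p$-th letter of $w$ is attached at $x_p-1$ and $x_p$. This is the standard diagram, up to the orientation of $\Delta$.

Appending a letter $\sigma_k$ to the word plumbs a positive Hopf band, always on the same side of the surface \cite{Sta}. Its core runs through the new band and the band $\sigma_k$ of $\delta$. Hence the monodromy is the product of the twists along the curves of the diagram, in the order of the word or in the reverse order.

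The choice of order and the orientation of $\Delta$ do not depend on $w$. Consider $w=\sigma_1^3$, whose link is $T(2,4)$ and whose monodromy has trace $1$ on homology. A product $\tau_{v_1}\tau_{v_2}\tau_{v_3}$ has trace $1$ if $\langle v_i,v_j\rangle=1$ for all $i<j$, and trace $-1$ if these numbers are all $-1$. So either both the order and the orientation are the standard ones, or both are reversed. Reversing both replaces $(\Sigma,h)$ by $(-\Sigma,h^{-1})$, which reverses the link. We may thus assume the first case.

Let $t_k$ be the product, in the order of the word, of the twists belonging to the letters $\sigma_k$. The curves of two different generators meet only if a letter $\sigma_k$ precedes a letter $\sigma_{k+1}$. So the monodromy equals $t_1t_2\cdots t_{s-1}$. On the other hand, listing the points $x_p$ in increasing order gives $h=t_{s-1}\cdots t_2t_1$. These two products are conjugate, because $t_k$ and $t_l$ commute for $|k-l|\geq2$.
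\end{proof}

Complex conjugation preserves the orientation of $S^3\subset\mathbb C^2$ and reverses the links of the polynomials in the table of Theorem~\ref{THM CY}. So the ambiguity in Lemma~\ref{lemma braid} is harmless for those links.

\begin{lemma}\label{lemma table}
In each row of the table, the closure of $\delta w'$ is the link of $f$.
\end{lemma}

\begin{proof}
Follow the roots $y$ as $x$ goes around a circle. For $y^p+x^q$, the $p$ roots rotate by the angle $2\pi q/p$, which gives $(\sigma_1\cdots\sigma_{p-1})^q=\delta w'$. For $y(y^p+x^q)$, there is one more root, fixed at the center. The rotation by $2\pi/p$ is then conjugate to $\varepsilon=\delta\sigma_1$, and we get $\varepsilon^q=\delta w'$.

The factor $x$ adds the braid axis. The resulting link is the closure of $\varepsilon^q\sigma_{p+1}\cdots\sigma_1\sigma_1\cdots\sigma_{p+1}$ on $p+2$ strands. This braid is conjugate to $\delta w'$.
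\end{proof}

\subsection{Periodic Monodromy}

\begin{proposition}\label{prop seifert}
Take the standard diagram of $A(w)$, and suppose that $h^\ell v_j=v_j$ for all $j$ and some $\ell\geq1$. Then its link $L$ is the link of one of the polynomials in the table.
\end{proposition}

\begin{proof}
The union of the chords is connected, so the curves $v_j$ fill $\Sigma$. The sum of their lengths is a proper function on Teichm\"uller space \cite{Ker}. Hence $h$ has finite order up to isotopies that may move the boundary. By Nielsen realization \cite{Ker}, it is represented by a periodic homeomorphism. Thus the exterior of $L$ is Seifert fibered.

By the theorem of Burde and Murasugi \cite{BM}, the unoriented link $L$ is one of the following:
\begin{enumerate}[label=\arabic*)]
\item an unknot together with parallel meridians;
\item a union of orbits of an action $t\cdot(x,y)=(t^\alpha x,t^\beta y)$, with $\alpha,\beta$ coprime and positive;
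\item the mirror image of a link as in 2).
\end{enumerate}
In case 1) the fiber is planar, which contradicts $\iota(v_1,v_2)=1$. For the other cases we use Lemma~\ref{lemma braid}. It shows that the linking numbers of $L$ are nonnegative, and that each component of $L$ is the closure of a positive braid.

In case 3), any two orbits link negatively when oriented by the action. So $L$ has at most two components, and if there are two, exactly one is oriented by the action. A nontrivial negative torus knot is not the closure of a positive braid, by the sign of its signature \cite{Rud1}. So the components are unknotted. Then $L$ is an unknot, a Hopf link, or the oriented boundary of an annulus made of orbits. A fiber has maximal Euler characteristic among Seifert surfaces, so $n\leq1$, a contradiction.

In case 2), any two orbits link positively. So the components are all oriented by the action, or all against it. Complex conjugation reduces the second possibility to the first. Thus $L$ is the link of
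\begin{equation}\label{eq f}
x^{\epsilon}y^{\eta}\prod_{j=1}^r(y^\alpha+z_jx^\beta),
\end{equation}
with $\epsilon,\eta\in\{0,1\}$ and distinct $z_j\in\mathbb C^*$. Its isotopy class does not depend on the $z_j$, so we may replace the product by $y^{r\alpha}+x^{r\beta}$. We may also exchange $x$ and $y$. Since $n\geq2$, we arrive at a polynomial in the table.
\end{proof}

\begin{proposition}\label{prop dimension}
Suppose that a diagram of $A$ defines the link of an isolated weighted homogeneous plane curve singularity with coprime weights $\alpha,\beta$ and degree $d$. Then $\nu^d\cong[2(d-\alpha-\beta)]$.
\end{proposition}

\begin{proof}
The polynomial has the form \eqref{eq f}, with $d=\epsilon\alpha+\eta\beta+r\alpha\beta$. The circle action is transverse to the fibers of the link, and a general orbit meets each fiber $d$ times. Near the boundary component $\partial_j$ of $\Sigma$, a general orbit runs $e_j$ times along the link, where $e_j$ is the order of the isotropy group of $\partial_j$. Therefore
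\[
h^d=\prod_j\tau_{\partial_j}^{e_j},\qquad\sum_j\frac1{e_j}=r+\frac{\epsilon}{\beta}+\frac{\eta}{\alpha}=\frac d{\alpha\beta}.
\]
By Corollary~\ref{cor periodic}, $\nu^d\cong[m]$ for some $m$. We have $m\geq0$, since $\nu$ preserves complexes in nonpositive degrees.

Fix $j$. Choose an arc $a_i$ with an endpoint on $\partial_j$, and let $b$ be the cocore of its handle. Since $Tb\cong b$, the one-dimensional spaces $\Hom^*(b,T^dW_i)$ and $\Hom^*(b,W_i)$ lie in the same degree. By Proposition~\ref{prop serre}, the degrees of $\Hom^*(V_i,T^dW_i)$ and $\Hom^*(V_i,W_i)$ differ by $m$.

Gradings are transported along curves by the winding number $\omega$. Consider the segment of $\hat a_i$ that runs from $b$ through $\partial_j$ to $v_i$. The map $h^d$ adds $e_j$ turns around $\partial_j$ to it. By (F2), we get $m=\pm e_j\,\omega(\partial_j)$, with a sign independent of $j$. The Poincar\'e--Hopf formula for line fields gives $\sum_j\omega(\partial_j)=\pm2\chi(\Sigma)$. Hence
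\[
m\cdot\frac d{\alpha\beta}=2(n-1).
\]
By \cite{MO}, $n=(d-\alpha)(d-\beta)/(\alpha\beta)$. So $m=2(d-\alpha-\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM CY}]
We use the standard diagram. Conditions i), ii) and iii) are equivalent by Corollary~\ref{cor periodic} and Theorem~\ref{THM gamma}.

Assume i). By Corollary~\ref{cor periodic} and Proposition~\ref{prop seifert}, the link of $A$ is the link of a polynomial in the table. This gives iv) by Lemma~\ref{lemma braid}. It also gives v), by Lemmas~\ref{lemma braid} and~\ref{lemma table} and Proposition~\ref{prop link to derived}.

Conversely, iv) implies ii) by Lemma~\ref{lemma braid} and Proposition~\ref{prop dimension}. In particular, the algebras in the table are fractionally Calabi--Yau. This property is a derived invariant, so v) implies ii). The last assertion follows from Proposition~\ref{prop dimension} and Theorem~\ref{thm CIM}.
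\end{proof}

\begin{corollary}
A linear Nakayama algebra with $n$ simple modules is fractionally Calabi--Yau if and only if $\nu^\ell A$ is a shift of $A$ for some $1\leq\ell\leq2n+2$.
\end{corollary}

\begin{proof}
In the three rows of the table, $d$ divides $pq$, $(p+1)q$ and $pq+p+q$ respectively. Each of these numbers is at most $2n+2$.
\end{proof}

\section{Final Remarks \& Examples}

\begin{remark}
The set $\cL(A)$ can be listed chord by chord. Suppose that $c_1,\ldots,c_{l-1}$ have been placed, and let $g$ be minimal with $g\sim l$. The ends of $c_l$ must lie in two prescribed gaps between the ends of $c_g,\ldots,c_{l-1}$. The connected family $c_1,\ldots,c_{g-1}$ must lie on one side of $c_l$. So there are at most two positions for $c_l$. There is at most one if $g=1$, or if some earlier chord crosses some but not all of $c_g,\ldots,c_{l-1}$.
\end{remark}

\begin{remark}
The set $\cL(A)$ depends only on the Kupisch series of $A$. So both classifications are independent of the algebraically closed field $\K$. Cyclic Nakayama algebras are not treated here.
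\end{remark}

\begin{example}
The first row of the table gives the algebra $\K\mathbb A_n/\rad^q$ with $n=(p-1)(q-1)$. Its link is the torus link $T(p,q)$. The isotopy $T(p,q)=T(q,p)$ and Theorem~\ref{THM derived} recover the Happel--Seidel symmetry between $\K\mathbb A_n/\rad^q$ and $\K\mathbb A_n/\rad^p$.
\end{example}

\begin{example}
Let $f=xy(y^2+x^3)$, so that $\alpha=2$, $\beta=3$ and $d=11$. The word is $w'=(\sigma_1\sigma_2\sigma_1)^3\sigma_3\sigma_2\sigma_1$. The algebra $A(w')$ has $12$ vertices, and its minimal relations are the paths
\[
1\to5,\qquad2\to7,\qquad3\to9,\qquad4\to11,\qquad5\to12 .
\]
By Theorem~\ref{THM CY}, $\nu^{11}\cong[12]$, and $\Gamma^{10}$ is a higher Auslander algebra of global dimension $22$. Writing $I_i=\nu P_i$, a direct computation of the orbit of $P_1$ agrees with this:
\begin{gather*}
P_1\mapsto P_4\mapsto P_{10}\mapsto I_{10}\mapsto P_2[4]\mapsto P_6[4]\mapsto P_{12}[4]\\
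\mapsto I_{12}[4]\mapsto P_3[8]\mapsto P_8[8]\mapsto I_8[8]\mapsto P_1[12].
\end{gather*}
\end{example}

\begin{example}
Let $w=\sigma_1\sigma_2(\sigma_2\sigma_1\sigma_3\sigma_2)^2\sigma_1^6$. Then $\delta w$ is conjugate to $(\sigma_2\sigma_1\sigma_3\sigma_2)^3\sigma_1^7$, whose closure is the $(2,13)$-cable of the trefoil. This is the link of an irreducible plane curve singularity, but it is not a torus knot. So the algebra $A(w)$, which has $16$ simple modules, is not fractionally Calabi--Yau, and none of its replicated algebras is a higher Auslander algebra. Homology does not detect this, since $h$ has finite order on $H_1(\Sigma)$ by \cite{Le}.
\end{example}

\end{document}
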